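\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=*,itemsep=4pt,topsep=5pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cantor}{2^\omega}
\newcommand{\leT}{\le_T}
\newcommand{\geT}{\ge_T}
\newcommand{\equivT}{\equiv_T}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\TD}{\mathsf{TD}}
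\newcommand{\PSP}{\mathsf{PSP}}
\newcommand{\LM}{\mathsf{LM}}
\newcommand{\Unif}{\mathsf{Unif}}
\newcommand{\DCR}{\mathsf{DC}_{\R}}
\newcommand{\ACR}{\mathsf{AC}_{\omega}(\R)}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\I}{\mathcal I}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}

\title{The second part of Martin's conjecture implies the first}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Part~I of Martin's conjecture follows from Part~II.
From any Turing-invariant function that is neither constant nor above the
identity on a cone, we construct infinitely many invariant functions above
the identity whose values are pairwise Turing incomparable at every real.
The proof uses the cone theorem, two regularity properties, and
uniformization. It applies under $\AD_{\R}$, under $\AD^+$, and hence in
$L(\R)$ under $\AD$. In these settings the whole conjecture is equivalent
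to its second part. We also show that the order-preserving case of Part~II,
taken as an axiom over $\ZF+\ACR$, gives an inner model with a Woodin
cardinal. By a theorem of Yu, the order-preserving case of Part~I has only
the strength of an inaccessible cardinal.
\end{abstract}

\section{Introduction and main statement}\label{sec:introduction}

A \emph{real} is an element of $\Cantor$, and the \emph{cone} above a real
$B$ is the set of reals that compute $B$. A function $f:\Cantor\to\Cantor$
is \emph{Turing invariant} if $X\equivT Y$ implies $f(X)\equivT f(Y)$, and
\emph{order preserving} if $Y\leT X$ implies $f(Y)\leT f(X)$. It is
\emph{uniformly order preserving} if there is $v:\omega\to\omega$ such that
$Y=\Phi_i^X$ implies $f(Y)=\Phi_{v(i)}^{f(X)}$. We write $f\le_M g$ if
$f(X)\leT g(X)$ for all $X$ in some cone. We call $f$ \emph{above the
identity} if $\id\le_M f$, and \emph{constant on a cone} if its values on
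some cone all have one Turing degree.

Martin's conjecture consists of two assertions, to be proved from
determinacy; see \cite{MSS2016}.
\begin{description}
 \item[Part I.] Every Turing-invariant function is constant on a cone or
 above the identity.
 \item[Part II.] The relation $\le_M$ prewellorders the Turing-invariant
 functions above the identity, and the successor of $f$ is
 $X\mapsto f(X)'$.
\end{description}

The two parts have been studied separately. For uniformly invariant
functions, Steel \cite{Steel1982} proved Part~II and Slaman--Steel
\cite{SlamanSteel1988} proved Part~I. For order-preserving functions,
Slaman--Steel proved the Borel case of Part~II and Lutz--Siskind
\cite{LutzSiskind2025} proved Part~I. Yu \cite{Yu2026} derived the
Lutz--Siskind theorem from regularity properties and found its exact
consistency strength. Without either restriction on the function, Steifer
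\cite{Steifer2026} recently proved a consequence of Part~I: a
countable-to-one Borel invariant function has cofinal range.

Part~II mentions only functions above the identity, so it appears to say
nothing about a counterexample to Part~I. Our main theorem shows that it
excludes every such counterexample. No order preservation or uniformity is
assumed. We know of no earlier implication between the two parts.

\begin{definition}\label{def:principles}
The hypotheses of the theorem are the following.
\begin{enumerate}[label=(\roman*)]
 \item $\TD$: every set of reals closed under $\equivT$ contains a cone or
 is disjoint from a cone.
 \item $\PSP$: every uncountable set of reals has a nonempty perfect subset.
 \item $\LM$: every set of reals is Lebesgue measurable.
 \item $\Unif$: whenever $R\subseteq\Cantor\times\Cantor$ has all its
 vertical sections nonempty, some function $c$ satisfies $R(X,c(X))$ for
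 every $X$.
\end{enumerate}
We write $\ACR$ and $\DCR$ for countable and dependent choice for reals.
Both follow from $\Unif$.
\end{definition}

\begin{theorem}\label{thm:main}
Work in $\ZF+\TD+\PSP+\LM+\Unif$. Suppose that a Turing-invariant function
$f$ is neither constant on a cone nor above the identity. Then there are
Turing-invariant functions $g_0,g_1,\dots$, with $g_0$ uniformly order
preserving, such that for every real $X$ some countable Turing ideal
$\I(X)$ has these properties:
\begin{enumerate}[label=(\roman*)]
 \item $X\in\I(X)$;
 \item for $m\ne n$, the reals computable from both $g_m(X)$ and $g_n(X)$
 are exactly the members of $\I(X)$;
 \item $g_n(X)\notin\I(X)$ for every $n$.
\end{enumerate}
In particular, each $g_n$ is above the identity, and $g_m(X)$ and $g_n(X)$
are Turing incomparable for all $X$ and all $m\ne n$.
\end{theorem}

\begin{corollary}\label{cor:main}
Assume $\ZF$ together with $\AD_{\R}$, or $\AD^+$, or $\AD+V=L(\R)$.
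If any two Turing-invariant functions above the identity are comparable
under $\le_M$, then Part~I holds. Consequently Martin's conjecture is
equivalent to Part~II.
\end{corollary}

\begin{remark}[Maps of degrees]
Under $\Unif$, every map from the Turing degrees to themselves is induced by
a Turing-invariant function. Theorem~\ref{thm:main} therefore also covers
the formulation for degree maps used in \cite{Yu2026}.
\end{remark}

Our second theorem separates the two parts in the order-preserving case.
Yu \cite[Theorem~1.4]{Yu2026} proved that order-preserving Part~I, as an
axiom over $\ZF+\ACR$, is equiconsistent with an inaccessible cardinal.
Order-preserving Part~II is far stronger.

\begin{theorem}[Consistency strength]\label{thm:strength}
Work in $\ZF+\ACR$. Suppose that any two uniformly order-preserving
functions above the identity are comparable under $\le_M$. Then:
\begin{enumerate}[label=(\roman*)]
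 \item the club filter on $\omega_1$ is a countably complete ultrafilter;
 \item there is an inner model of $\ZFC$ with a Woodin cardinal.
\end{enumerate}
In particular, both conclusions follow from Part~II for order-preserving
functions.
\end{theorem}

These results have limits. We prove neither part of the conjecture. We do
not obtain Corollary~\ref{cor:main} from $\AD+\DCR$ alone, and the functions
$g_n$ are not shown to be Borel when $f$ is Borel. The hypothesis of
Theorem~\ref{thm:strength} holds under $\AD+\mathsf{DC}$ by
\cite{Steel1982}, so its strength lies between one Woodin cardinal and
infinitely many; we do not close this gap.

The obvious way to raise a counterexample $f$ above the identity is to form
$X\oplus f(X)$, but nothing evidently prevents this from being an iterate
of the jump. We instead evaluate $f$ far above $X$. The central object is
the ideal $\I(X)$ of reals computed by $X\oplus f(Y)$ for a cone of $Y$.
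If it is uncountable, a continuous decoder recovers $Y$ from $f(Y)$ and one
fixed oracle. This adapts the argument of \cite[Section~4]{Yu2026}, which is
related to Kihara's in \cite[Section~4.3]{LutzSiskind2025}; membership in
$\I(X)$ takes over the role that order preservation plays there. Steifer's
decoding method then removes the fixed oracle, so $f$ is above the identity.
If the ideal is always countable, values of $f$ at rapidly increasing
arguments form exact pairs for it, and these arguments can be chosen
invariantly.

Section~\ref{sec:preliminaries} collects three lemmas, and
Section~\ref{sec:oracle} removes the fixed oracle.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:main-proof},
Corollary~\ref{cor:main} in Section~\ref{sec:applications}, and
Theorem~\ref{thm:strength} in Section~\ref{sec:strength}.

\section{Continuous codes and invariant majorants}\label{sec:preliminaries}

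Sections~\ref{sec:preliminaries}--\ref{sec:main-proof} take place in
$\ZF+\DCR$, with further hypotheses named where they are needed. By choosing
bases and joining them, we see that the intersection of countably many cones
contains a cone.

Let $(\Phi_e)_{e\in\omega}$ be a standard enumeration of the oracle programs
with outputs in $\{0,1\}$. Fix a computable operation $(e,i)\mapsto e\circ i$
such that
\begin{equation}\label{eq:composition}
 \Phi_{e\circ i}^X=\Phi_e^Y\qquad\text{whenever }Y=\Phi_i^X\text{ is total}.
\end{equation}
This is an equality of partial functions.

\begin{lemma}[Continuous codes]\label{lem:code}
Let $D\subseteq\Cantor$ and let $h:D\to\Cantor$ be continuous. There is a
real $K$ such that $h(X)\leT K\oplus X$ for every $X\in D$.
\end{lemma}

\begin{proof}
Let $K$ code the triples $(\sigma,n,j)$ such that $h(X)(n)=j$ for all
$X\in D$ extending $\sigma$. To compute $h(X)(n)$, search $K$ for a triple
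$(\sigma,n,j)$ with $\sigma\subseteq X$.
\end{proof}

The next construction is of the same kind as the increasing moduli of
\cite{LutzSiskind2025}.

\begin{lemma}[Invariant majorants]\label{lem:majorant}
From any function $b:\Cantor\to\Cantor$ one can define a uniformly
order-preserving function $b^*$ such that $X\oplus b(X)\leT b^*(X)$ for
every $X$.
\end{lemma}

\begin{proof}
Let column $e$ of $b^*(X)$ be $\Phi_e^X\oplus b(\Phi_e^X)$ if $\Phi_e^X$ is
total, and $0^\omega$ otherwise. One of these columns is $X\oplus b(X)$.
If $Y=\Phi_i^X$, then by \eqref{eq:composition} column $e$ of $b^*(Y)$ is
column $e\circ i$ of $b^*(X)$.
\end{proof}

\begin{lemma}[Avoiding countable sets]\label{lem:avoid}
Assume $\TD$. If $f$ is Turing invariant and not constant on any cone, and
$C$ is a countable set of reals, then $f(Y)\notin C$ for all $Y$ in some
cone.
\end{lemma}

\begin{proof}
For each $Z\in C$, the invariant set $\{Y:f(Y)\equivT Z\}$ contains no cone,
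so it is disjoint from one. Intersect these countably many cones.
\end{proof}

\section{Removing a fixed oracle}\label{sec:oracle}

Steifer \cite[Lemma~3.1]{Steifer2026} proved that if $f$ is a
countable-to-one Borel invariant function and $B$ is a real, then
$B\leT f(B\oplus u)$ for most reals $u$. We need a version for measurable
functions and give a full proof. The decoder in Lemma~\ref{lem:decode} is
Steifer's. We use Kesten's theorem in place of his variance estimate.

Let $\Lambda$ be the free group of rank $128$, and let $S$ consist of its
free generators and their inverses. Give $\Omega=2^{\Z\times\Lambda}$ the
fair-coin measure $\lambda$, and identify $\Omega$ with $\Cantor$ through a
computable listing of $\Z\times\Lambda$. For $s\in S$, put
\[
 (L_su)(k,h)=u(k+1,hs).
\]
Each $L_s$ preserves $\lambda$ and is a computable bijection with computable
inverse.

\begin{lemma}[Majorities]\label{lem:majority}
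If $E\subseteq\Omega$ is measurable and $\lambda(E)\le1/4$, then
\[
 \lambda\{u: L_su\in E\text{ for at least half of all }s\in S\}
 \le\lambda(E)/4.
\]
\end{lemma}

\begin{proof}
Let $H$ be the space of functions in $L^2(\lambda)$ with integral $0$. It has
an orthonormal basis of Walsh characters, indexed by the nonempty finite
subsets of $\Z\times\Lambda$. Since $\Lambda$ is torsion free, its action by
translation of the second coordinate permutes this basis freely. So $H$ is
a direct sum of copies of the regular representation of $\Lambda$. By
Kesten's theorem \cite{Kesten1959}, averaging over $S$ has norm
$\sqrt{255}/128<1/8$ on $H$. The operator
\[
 M\varphi=\frac1{|S|}\sum_{s\in S}\varphi\circ L_s
\]
is this average composed with the isometry that shifts the first coordinate.
Hence $M$ too has norm below $1/8$ on $H$.

Put $q=\lambda(E)$. Then $\|M1_E-q\|_2^2\le q/64$. On the set in the
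statement we have $M1_E-q\ge1/4$, so Chebyshev's inequality bounds its
measure by $16q/64$.
\end{proof}

Given a real $B$, set $B(k)=0$ for $k<0$. For $m\in\omega$ and $u\in\Omega$,
define
\[
 u^{(m)}(k,h)=u(k,h)+B(m+k)\pmod2 .
\]
The map $u\mapsto u^{(m)}$ preserves $\lambda$, and
\begin{equation}\label{eq:shift}
 L_s\bigl(u^{(m)}\bigr)=(L_su)^{(m+1)}.
\end{equation}

\begin{lemma}[Decoding, after Steifer]\label{lem:decode}
Let $F:\Omega\to\Cantor$ be measurable and injective. Suppose that
$F(u)(0)=u(0,1_\Lambda)$ and $F(L_su)\leT F(u)$ for all $u\in\Omega$ and
$s\in S$. Then, for every real $B$,
\[
 \lambda\{u:B\leT F(u)\oplus F(u^{(0)})\}\ge3/4 .
\]
\end{lemma}

\begin{proof}
\emph{Programs that are usually correct.}
For each $u$, let $e(u)$ be the least code of a tuple of programs computing
the reals $F(L_su)$, $s\in S$, from $F(u)$. The function $e$ is measurable.
By Lusin's theorem, $F$ and $e$ are both continuous on a compact set $C$ with
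$\lambda(C)\ge15/16$. Since $F$ is injective, $e\circ F^{-1}$ is a continuous
integer-valued function on the compact set $F[C]$. It is therefore given by
a finite table that consults finitely many bits of its argument. Using this
table we obtain Turing functionals $\Psi_s$ such that
\begin{equation}\label{eq:good}
 \Psi_s(F(u))=F(L_su)\qquad(u\in C,\ s\in S).
\end{equation}

\emph{The decoder.}
Define programs $\Delta_j$ with two oracles, uniformly in $j$. Let
$\Delta_0(X,Y)=X(0)+Y(0)\pmod 2$. The program $\Delta_{j+1}(X,Y)$ runs all the
computations
\[
 \Delta_j(\Psi_s(X),\Psi_s(Y))\qquad(s\in S)
\]
in parallel, and returns a bit once more than half of them have returned it.
A computation that asks for an undefined oracle bit never halts.

\emph{The error bound.}
Let $E_{m,n}$ be the set of $u$ such that, for some $j<n$, the computation
$\Delta_j(F(u),F(u^{(m)}))$ does not halt with value $B(m+j)$. We show by
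induction on $n$ that $\lambda(E_{m,n})\le1/4$ for every $m$. The sets
$E_{m,0}$ are empty.

The computation for $j=0$ is always correct, by the assumption on $F(u)(0)$.
Suppose that $u$ and $u^{(m)}$ lie in $C$. By \eqref{eq:shift} and
\eqref{eq:good}, the computations run by $\Delta_{j+1}(F(u),F(u^{(m)}))$ are
\[
 \Delta_j\bigl(F(L_su),F((L_su)^{(m+1)})\bigr)\qquad(s\in S).
\]
If fewer than half of the points $L_su$ lie in $E_{m+1,n}$, then for each
$j<n$ a majority of these computations return $B(m+1+j)$. In that case
$u\notin E_{m,n+1}$. Lemma~\ref{lem:majority} and the induction hypothesis
give
\[
 \lambda(E_{m,n+1})\le\frac1{16}+\frac1{16}+\frac14\lambda(E_{m+1,n})
 \le\frac14 .
\]
The sets $E_{0,n}$ increase with $n$, so their union has measure at most
$1/4$. Outside the union, $B(j)=\Delta_j(F(u),F(u^{(0)}))$ for every $j$.
\end{proof}

\begin{proposition}\label{prop:absorb}
Assume $\TD+\LM$. Let $f$ be Turing invariant, and suppose that some real $K$
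satisfies
\begin{equation}\label{eq:fixed-oracle}
 Y\leT K\oplus f(Y)\qquad(Y\geT K).
\end{equation}
Then $f$ is above the identity.
\end{proposition}

\begin{proof}
Fix $B\geT K$. For $u\in\Omega$, let $i(u)$ be the least index of a program
computing $B\oplus u$ from $K\oplus f(B\oplus u)$. Let $F(u)$ be the real
obtained by writing the bit $u(0,1_\Lambda)$, then the word $0^{i(u)}1$, and
then $f(B\oplus u)$. The value $F(u)$ determines $u$, so $F$ is injective.
It is measurable by $\LM$, and $F(u)\equivT f(B\oplus u)$.

The reals $B\oplus u$, $B\oplus L_su$ and $B\oplus u^{(0)}$ have the same
degree. By invariance of $f$, so do $F(u)$, $F(L_su)$ and $F(u^{(0)})$.
Lemma~\ref{lem:decode} now gives $u$ with $B\leT f(B\oplus u)$. For
$Y=B\oplus u$ we have $K\leT f(Y)$, and hence $Y\leT f(Y)$ by
\eqref{eq:fixed-oracle}. Since $B$ was arbitrary, the invariant set
$\{Y:Y\leT f(Y)\}$ meets every cone. By $\TD$ it contains one.
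\end{proof}

\section{The eventual ideal and the proof of the main theorem}
\label{sec:main-proof}

Throughout this section, $f$ is a Turing-invariant function.

\begin{definition}\label{def:ideal}
The \emph{eventual ideal} of $f$ over a real $X$ is
\[
 \I(X)=\{Z:\ Z\leT X\oplus f(Y)\text{ for all $Y$ in some cone}\}.
\]
The cone is allowed to depend on $Z$.
\end{definition}

The set $\I(X)$ contains $X$ and is closed downward under $\leT$. It is
closed under joins, because two cones contain a common cone. If $f$ is above
the identity, then $\I(X)$ contains every real. The next proposition gives a
strong converse.

\begin{proposition}[The ideal dichotomy]\label{prop:dichotomy}
Assume $\TD+\PSP+\LM+\Unif$. If $\I(X)$ is uncountable for some $X$, then
$f$ is above the identity.
\end{proposition}

\begin{proof}
By $\PSP$ there is a continuous injection $h:\Cantor\to\I(X)$. By $\Unif$
there is a function $c$ such that
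\[
 h(U)\leT X\oplus f(Y)\qquad\text{whenever }Y\geT c(U).
\]
By $\LM$ and Lusin's theorem, $c$ is continuous on a nonempty perfect set.
Let $q$ be a homeomorphism from $\Cantor$ onto that set, and put
$\alpha=c\circ q$ and $\beta=h\circ q$. Both maps are continuous and $\beta$
is injective. Thus $\beta^{-1}$ is continuous on the compact range of
$\beta$. Lemma~\ref{lem:code} provides a real $K\geT X$ such that
\[
 \alpha(Y)\leT K\oplus Y\quad\text{and}\quad Y\leT K\oplus\beta(Y)
 \qquad(Y\in\Cantor).
\]

Let $Y\geT K$. The first inequality says that $Y$ lies in the cone above
$\alpha(Y)$. Therefore $\beta(Y)\leT X\oplus f(Y)$, and the second inequality
gives $Y\leT K\oplus f(Y)$. This is \eqref{eq:fixed-oracle}, so
Proposition~\ref{prop:absorb} applies.
\end{proof}

When the ideal is countable, values of $f$ can serve in place of the generic
upper bounds in Spector's exact pair construction \cite{Spector1956}.

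\begin{lemma}[Exact upper bounds]\label{lem:exact}
Assume $\TD$. Suppose that $f$ is not constant on any cone and that $\I(X)$
is countable. For every real $W$ there is a real $B$ such that every
$Y\geT B$ satisfies:
\begin{enumerate}[label=(\alph*)]
 \item $X\oplus f(Y)$ computes every member of $\I(X)$;
 \item every real computable from both $W$ and $X\oplus f(Y)$ lies in
 $\I(X)$;
 \item $f(Y)\notin\I(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each member of $\I(X)$ is computed by $X\oplus f(Y)$ on some cone. There are
countably many members, so (a) holds on a cone.

Now let $Z\leT W$ with $Z\notin\I(X)$. The invariant set
$\{Y:Z\leT X\oplus f(Y)\}$ contains no cone, by the definition of $\I(X)$.
By $\TD$ it is disjoint from a cone. There are countably many such $Z$, so
(b) holds on a cone. Finally, (c) holds on a cone by Lemma~\ref{lem:avoid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
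Since $f$ is not above the identity, Proposition~\ref{prop:dichotomy} shows
that $\I(X)$ is countable for every $X$. Clause (i) holds by
Definition~\ref{def:ideal}.

For each $X$, some real outside $\I(X)$ computes every member of $\I(X)$:
take the jump of the join of an enumeration. Using $\Unif$, choose such a
real $a(X)$ for every $X$, and put $g_0=a^*$ as in Lemma~\ref{lem:majorant}.
Then $g_0$ is uniformly order preserving. Also $g_0(X)$ computes $a(X)$, so
it computes every member of $\I(X)$ and does not belong to $\I(X)$.

Using $\Unif$ again, choose for all $X$ and $W$ a real $b(X,W)$ that serves
as $B$ in Lemma~\ref{lem:exact}. Define recursively
\begin{align*}
 b_n(X)&=b\bigl(X,\ g_0(X)\oplus\dots\oplus g_n(X)\bigr),\\
 g_{n+1}(X)&=X\oplus f\bigl(b_n^*(X)\bigr).
\end{align*}
The function $b_n^*$ is order preserving and $f$ is invariant, so $g_{n+1}$
is invariant.

Fix $X$ and $n$. Since $b_n^*(X)\geT b_n(X)$, the conclusions of
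Lemma~\ref{lem:exact} hold with $Y=b_n^*(X)$ and
$W=g_0(X)\oplus\dots\oplus g_n(X)$. By (a), $g_{n+1}(X)$ computes every
member of $\I(X)$. By (b), every real computable from both $g_{n+1}(X)$ and
$g_m(X)$, where $m\le n$, lies in $\I(X)$. By (c), $g_{n+1}(X)\notin\I(X)$.
This proves (ii) and (iii).

Clauses (i) and (ii) give $X\leT g_n(X)$. If $g_m(X)\leT g_n(X)$ with
$m\ne n$, then (ii) puts $g_m(X)$ in $\I(X)$, contrary to (iii).
\end{proof}

\begin{remark}[Where uniformization is used]\label{rem:unif}
Beyond its consequence $\DCR$, the principle $\Unif$ was applied three times:
to obtain $c$ in Proposition~\ref{prop:dichotomy}, and to obtain $a$ and $b$
above. Each of the three relations is projective in $f$, meaning that it is
definable from $f$ and real parameters by quantification over reals.
\end{remark}

\begin{remark}[How much of Part II is used]
The proof uses neither well-foundedness nor the successor clause. To deduce
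Part~I, it suffices to compare each invariant function above the identity
with each uniformly order-preserving function above the identity, since
$g_0$ and $g_1$ are such a pair.
\end{remark}

\section{Determinacy and \texorpdfstring{$L(\R)$}{L(R)}}
\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Under $\AD$, the principle $\TD$ is Martin's cone theorem \cite{Martin1968},
and $\PSP$ and $\LM$ are classical; see \cite[Section~27]{Kanamori2003}.
The axiom $\AD_{\R}$ also implies $\Unif$. In that case
Theorem~\ref{thm:main} applies directly: a counterexample to Part~I gives two
functions above the identity that are incomparable under $\le_M$.

Next assume $\AD^+$, which includes $\DCR$. We use two theorems of Woodin
\cite{Larson2023}: every true $\Sigma^2_1$ statement has a witness in
$\boldsymbol\Delta^2_1$, and $\boldsymbol\Sigma^2_1$ has the scale property.
The failure of Part~I is a $\Sigma^2_1$ statement. So if Part~I fails, there
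is a counterexample $f$ whose graph is in $\boldsymbol\Delta^2_1$. This class
is closed under Boolean operations and quantification over reals. Hence every
relation projective in $f$ belongs to it, and can be uniformized by the scale
property. By Remark~\ref{rem:unif}, the proof of Theorem~\ref{thm:main} goes
through for this $f$.

Finally, $\AD+V=L(\R)$ implies $\AD^+$. In this case the two facts just used
are due to Solovay and to Martin--Steel \cite{MartinSteel1983}.
\end{proof}

There is also a version that is compatible with the axiom of choice.

\begin{corollary}
Assume $\ZFC$ and projective determinacy. If any two projective
Turing-invariant functions above the identity are comparable under $\le_M$,
then Part~I holds for all projective functions.
\end{corollary}

\begin{proof}
Projective determinacy gives $\TD$, $\PSP$ and $\LM$ for projective sets, and
gives projective uniformizations of projective relations
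\cite[Chapter~6]{Moschovakis2009}. If $f$ is projective, we may thus take the
functions $c$, $a$ and $b$ of Section~\ref{sec:main-proof} to be projective.
Then the other principles are applied only to projective sets, and $g_0$ and
$g_1$ are projective.
\end{proof}

Steel conjectured that every Turing-invariant function agrees in degree, on a
cone, with a uniformly invariant one; see \cite{Steel1982,MSS2016}. This
conjecture reduces in the same way.

\begin{corollary}
Assume $\mathsf{DC}$ and one of the theories in Corollary~\ref{cor:main}. If
Steel's conjecture holds for the functions above the identity, then it holds
for all Turing-invariant functions.
\end{corollary}

\begin{proof}
By the hypothesis and \cite{Steel1982}, any two invariant functions above the
identity are comparable. Corollary~\ref{cor:main} gives Part~I. Every
remaining function is therefore constant on a cone, and constant functions
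are uniformly invariant.
\end{proof}

\section{A Woodin cardinal from the order-preserving case}
\label{sec:strength}

We now drop determinacy and work in $\ZF+\ACR$. In this theory $\omega_1$ is
regular.

\subsection{Deciding sets of ordinals}

Call a function $\rho$ from the reals to the ordinals \emph{monotone} if
$Y\leT X$ implies $\rho(Y)\le\rho(X)$. An order-preserving function must
carry at $X$ all the information that it carries below $X$. The following
recursion allows it to record, nevertheless, one new fact about $\rho(X)$.

\begin{proposition}\label{prop:switch}
Let $\rho$ be monotone and let $A$ be a set of ordinals. There are uniformly
order-preserving functions $p_0,p_1$ above the identity such that, for every
real $X$,
\[
 p_0(X)<_Tp_1(X)\ \text{ if }\rho(X)\in A,
 \qquad
 p_1(X)<_Tp_0(X)\ \text{ if }\rho(X)\notin A.
\]
\end{proposition}

\begin{proof}
We define both functions by recursion on $\rho(X)$. Say that an index $e$
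\emph{descends from $X$} if $\Phi_e^X$ is total and
$\rho(\Phi_e^X)<\rho(X)$. Put
\[
 C_e(X)=
 \begin{cases}
  1^\frown\bigl(p_0(\Phi_e^X)\oplus p_1(\Phi_e^X)\bigr),
     &\text{if $e$ descends from $X$},\\
  0^\omega,&\text{otherwise},
 \end{cases}
\]
and $D(X)=X\oplus\bigoplus_eC_e(X)$. Let $\chi(X)$ be $1$ if $\rho(X)\in A$
and $0$ otherwise, and define
\[
 p_k(X)=
 \begin{cases}
  1^\frown D(X)',&\text{if }k=\chi(X),\\
  0^\frown D(X),&\text{if }k\ne\chi(X).
 \end{cases}
\]
Both functions compute $X$, and the required strict inequalities hold because
$D(X)<_TD(X)'$.

Suppose $Y=\Phi_i^X$. We compute $p_k(Y)$ from $p_k(X)$, uniformly in $i$.
First recover $D(X)$, using the leading bit of $p_k(X)$ to tell the two cases
apart. Then read the leading bit of $C_i(X)$. If it is $1$, the real
$p_k(Y)$ can be read from $C_i(X)$.

If it is $0$, then $\rho(Y)=\rho(X)$ by monotonicity, so $\chi(Y)=\chi(X)$.
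By \eqref{eq:composition}, an index $e$ descends from $Y$ exactly when
$e\circ i$ descends from $X$, and $C_e(Y)=C_{e\circ i}(X)$. Thus $D(Y)$ is
computable from $D(X)$, and $D(Y)'$ from $D(X)'$, uniformly in $i$. Since
$p_k(Y)$ and $p_k(X)$ are defined by the same case, this computes $p_k(Y)$.
\end{proof}

For a real $Z$, let $\Ad(Z)$ be the set of countable $Z$-admissible ordinals
greater than $\omega$, and let $\omega_1^Z$ be its least member. Sacks's
theorem \cite{Sacks1976}, relativized to $Z$, states that
\begin{equation}\label{eq:Sacks}
 \Ad(Z)=\{\omega_1^X:X\geT Z\}.
\end{equation}
The set $\Ad(Z)$ contains a club, namely the set of $\gamma<\omega_1$ with
$L_\gamma[Z]\prec L_{\omega_1}[Z]$.

\begin{corollary}\label{cor:admissible}
Under the hypothesis of Theorem~\ref{thm:strength}, for every
$A\subseteq\omega_1$ there is a real $Z$ such that $\Ad(Z)\subseteq A$ or
$\Ad(Z)\cap A=\varnothing$. If $A$ contains a club, the first alternative
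holds.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:switch} to $\rho(X)=\omega_1^X$. If
$p_0\le_Mp_1$, then $\omega_1^X\in A$ on a cone. If $p_1\le_Mp_0$, then
$\omega_1^X\notin A$ on a cone. Let $Z$ be a base of the cone and use
\eqref{eq:Sacks}. The last assertion holds because any two clubs meet.
\end{proof}

\subsection{The lower bound}

The following form of the core model theorem requires no measurable cardinal.

\begin{theorem}[Jensen--Steel {\cite[Theorem~1.1]{JensenSteel2013}}]
\label{thm:K}
Work in $\ZFC$, and suppose that there is no proper class inner model with a
Woodin cardinal. There is a definable inner model $K$ of $\ZFC$ such that:
\begin{enumerate}[label=(\alph*)]
 \item its definition yields the same class in every set-generic extension;
 \item $(\delta^+)^K=\delta^+$ for every singular cardinal $\delta$.
\end{enumerate}
\end{theorem}

The argument for (ii) below is modeled on Harrington's \cite{Harrington1978},
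where $0^\#$ is obtained from a real $Z$ such that all $Z$-admissible
ordinals are cardinals of $L$.

\begin{proof}[Proof of Theorem~\ref{thm:strength}]
By Corollary~\ref{cor:admissible}, every subset of $\omega_1$ contains a club
or is disjoint from one. If each of the sets $A_n$ contains a club, use
$\ACR$ to choose reals $Z_n$ with $\Ad(Z_n)\subseteq A_n$. Then
$\Ad(\bigoplus_nZ_n)\subseteq\bigcap_nA_n$. This proves (i).

It follows that there is no $\omega_1$-sequence of distinct reals. Indeed, by
countable completeness such a sequence would be constant on a club.
Consequently $\omega_1$ is strongly inaccessible in every inner model $N$ of
$\ZFC$. It is regular there, and for $\gamma<\omega_1$ the set
$\mathcal P(\gamma)^N$ is well-orderable and injects into $\Cantor$, so it is
countable.

Suppose that (ii) fails. Then Theorem~\ref{thm:K} applies in every inner
model of $\ZFC$. Let $K$ be the core model of $\HOD$. The limit cardinals of
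$K$ below $\omega_1$ form a club, so Corollary~\ref{cor:admissible} gives a
real $Z$ such that
\begin{equation}\label{eq:limit-cardinals}
 \text{every member of $\Ad(Z)$ is a limit cardinal of $K$.}
\end{equation}

By Vop\v enka's theorem, $Z$ belongs to a set-generic extension $N=\HOD[G]$
contained in $V$. This needs no choice: the ordinal-definable sets of reals
form a Boolean algebra with a copy in $\HOD$, and those containing $Z$
determine the generic filter $G$. By Theorem~\ref{thm:K}(a), the core model
of $N$ is again $K$.

Let $\delta=\aleph_\omega^N$ and $\gamma=(\delta^+)^N$. Since $\omega_1$ is
inaccessible in $N$, we have $\gamma<\omega_1$. Since $L[Z]\subseteq N$, the
ordinal $\gamma$ is an uncountable cardinal of $L[Z]$, and so
$\gamma\in\Ad(Z)$. But Theorem~\ref{thm:K}(b), applied in $N$, gives
$\gamma=(\delta^+)^K$. This contradicts \eqref{eq:limit-cardinals}.
\end{proof}

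\begin{remark}[The Solovay model]
Order-preserving Part~I holds in the choiceless Solovay model
\cite{Yu2026}. When the ground model is $L$, that model has no inner model
with a Woodin cardinal, so order-preserving Part~II fails in it. Thus, if an
inaccessible cardinal is consistent, the order-preserving case of Part~I does
not imply that of Part~II over $\ZF+\mathsf{DC}$.
\end{remark}

\end{document}
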